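\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[prop]{Definition}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\def\Dx{\Delta_x}
\def\Nx{\nabla_x}
\def\Dt{\partial_t}
\def\Cal{\mathcal}
\def\eb{\varepsilon}
\def\dist{\operatorname{dist}}
\def\one{\mathbf 1}

\begin{document}

\title[The critical growth exponent]{The critical growth exponent for wave equations with fractional damping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Defocusing wave equations with the damping $(-\Dx)^\theta\Dt u$, $\frac12<\theta<\frac34$, and a nonlinearity growing like $|u|^qu$ are studied in bounded 3D domains. Their energy solutions are known to be unique for $q<\frac{8\theta}{3-4\theta}$. We prove that this exponent is sharp. At the exponent itself, uniqueness still holds thanks to an extra regularity in time. For every larger $q$, a dense set of initial data generates a continuum of solutions satisfying the energy inequality. This holds in particular for the unforced equation with a pure power nonlinearity. The main tool is a microstructure in the initial data which imitates an arbitrary external force.
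\end{abstract}

\subjclass[2020]{35A02, 35L71, 35R11, 35B33}
\keywords{damped wave equation, fractional damping, critical exponent, energy solutions, non-uniqueness}
\maketitle
\tableofcontents

\section{Introduction}

The damped wave equation
\begin{equation}\label{0.eq}
\Dt^2u+\gamma(-\Dx)^\theta\Dt u-\Dx u+f(u)=g,\qquad u\big|_{\partial\Omega}=0,
\end{equation}
describes oscillations in a medium whose attenuation is a power of the frequency. Here $\Omega\subset\R^3$ is a smooth bounded domain, $\gamma>0$, $\theta\in[0,1]$, and $(-\Dx)^\theta$ is the spectral power of the Dirichlet Laplacian. The force $g\in L^2(\Omega)$ does not depend on time. The nonlinearity $f\in C^1(\R)$ is defocusing, with growth exponent $q>0$:
\begin{equation}\label{0.f}
-C+\kappa|u|^q\le f'(u)\le C(1+|u|^q),\qquad\kappa>0.
\end{equation}
This family joins the weakly damped equation ($\theta=0$) to the strongly damped one ($\theta=1$). Its linear part generates an analytic semigroup when $\theta\ge\frac12$, see \cite{CT}.

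Sufficiently regular solutions of \eqref{0.eq} satisfy
\begin{equation}\label{0.energy}
\frac d{dt}E(u,\Dt u)=-\gamma\|(-\Dx)^{\theta/2}\Dt u\|^2_{L^2},
\end{equation}
where $F(u):=\int_0^uf(s)\,ds$ and
$$
E(u,\Dt u):=\tfrac12\|\Dt u\|_{L^2}^2+\tfrac12\|\Nx u\|_{L^2}^2+(F(u),1)-(g,u).
$$
Solutions with bounded energy and finite dissipation are called \emph{energy solutions}. They exist for every $q$ and all initial data in
$$
\Cal E:=[H^1_0(\Omega)\cap L^{q+2}(\Omega)]\times L^2(\Omega).
$$
The theory of the solution semigroup and its attractors rests on their uniqueness. By the \emph{critical exponent} $q_*(\theta)$ we mean the value of $q$ at which uniqueness breaks down.

Let us recall what is known. For $\theta<\frac12$, well-posedness is available in Strichartz classes: for $q\le4$ if $\theta=0$ \cite{BLP,KSZ}, and for $q<4$ if $0<\theta<\frac12$ \cite{Sav}. For $\theta=\frac12$, Savostianov and Zelik \cite{SZ} reached the quintic case $q=4$ by finding a hidden space regularity of energy solutions. For $\theta=1$, quintic growth was long believed to be critical as well (see \cite{PZ}). However, Kalantarov and Zelik \cite{KZ} proved uniqueness for all $q$ when $\theta\ge\frac34$, and for
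\begin{equation}\label{0.q}
q<q_\theta:=\frac{8\theta}{3-4\theta}\qquad\text{when }\ \tfrac12<\theta<\tfrac34.
\end{equation}
The same restriction, usually written as $q+1<\frac{3+4\theta}{3-4\theta}$, underlies the later work on Kirchhoff models and unbounded domains, see \cite{YDL,CDY}.

The number $q_\theta$ is suggested by scaling, but this does not prove that it is sharp. As pointed out in \cite{SZ}, the true value of $q_*(\theta)$ is unknown because there are no counterexamples, and a hidden Lyapunov functional might even make it infinite. To the best of our knowledge, neither the case $q=q_\theta$ nor any case $q>q_\theta$ has been decided.

In this paper we settle both cases and prove that
\begin{equation}\label{0.main}
q_*(\theta)=\frac{8\theta}{3-4\theta},\qquad \tfrac12<\theta<\tfrac34 .
\end{equation}
For $q\le q_\theta$, including the endpoint, every energy solution is unique and satisfies the energy equality (Theorem \ref{Th.uni}). For $q>q_\theta$, there is a dense set of initial data in $\Cal E$, each of which generates a continuum of energy solutions (Theorem \ref{Th.non}). These solutions are limits of Galerkin approximations and satisfy the strong energy inequality, so they are the analogues of Leray--Hopf solutions.

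Neither the nonlinearity nor the force is adapted to the construction. It works for every $\gamma$, $\Omega$ and $g$, including $g=0$. It covers $f(u)=|u|^qu$ and every polynomial of odd degree $q+1$ with positive leading coefficient. For example, if $f(u)=u^7$ and $\theta>\frac12$, then uniqueness holds for all data exactly when $\theta\ge\frac9{16}$.

We now describe the mechanism. With a time-dependent force at our disposal, we could prescribe a sequence of short pulses concentrating at $t=0$, $x=0$. Each pulse would amplify the perturbation emitted by the previous, smaller one. This is the scenario of non-uniqueness through self-similar instability, proposed for the Navier--Stokes equations in \cite{JS} and realized with a force in \cite{Vi,ABC}. The difficulty is to remove the force.

For $\theta>\frac12$, the damping acts on short waves so strongly that rapid oscillations of $u$ are almost frozen. A small ball filled with such oscillations behaves as a stiff linear spring. When displaced, it relaxes against the damping and exerts a force proportional to $e^{-lt}$ on its surroundings. We choose the balls so small that their total stiffness is negligible while their total force is not. Sums of exponentials are dense, so \emph{any} force can be imitated in this way. The energy cost is very large, but it is only a constant factor, and for $q>q_\theta$ a constant factor is removed by passing to a smaller scale.

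Several ingredients come from elsewhere. Small inclusions with a collective effect are classical in homogenization \cite{CM}. Lacunary initial data driving a cascade from small to large scales were used in \cite{CP}. Our stability estimate combines the relative energy method for supercritical wave equations \cite{Str} with the subtraction of a linear part, as in \cite{Cal}. The uniqueness proof uses the multiplier of \cite{KZ} and an Onsager-type argument in the time variable, cf.\ \cite{CET}. For other recent non-uniqueness results, we refer to \cite{HQSZ} (unforced Navier--Stokes equations), \cite{GHLL} (supercritical heat equations) and \cite{QZ} (singular weak solutions of semilinear wave equations).

The paper is organized as follows. Section \ref{s1} contains the assumptions and the scaling rules, and Section \ref{s2} introduces energy solutions. Uniqueness up to the critical exponent is proved in Section \ref{s3}. The microstructure is built in Section \ref{s4} and is used in Section \ref{s5} to prove non-uniqueness. Some facts on the fractional Laplacian in expanding domains are verified in Appendix \ref{s6}.

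Finally, we note two limits of the result. Our initial data are singular at one point, so nothing is claimed about blow-up of smooth solutions (for the undamped equation in higher dimensions, see \cite{CIP}). The range $\theta\le\frac12$, where short waves are not frozen, is not treated.

\section{Preliminaries}\label{s1}

Throughout the paper, $\frac12<\theta<\frac34$. We denote the Dirichlet Laplacian $-\Dx$ by $A$ and set $B:=A^\theta$. The space $H^s_\Delta$ carries the norm $\|A^{s/2}\cdot\|$. Here $\|\cdot\|$ is the norm of $L^2$, and $\|\cdot\|_p$ is the norm of $L^p$. In the whole space we write $\Lambda:=(-\Dx)^{1/2}$ and $\|\cdot\|_{\dot H^{-\theta}}:=\|\Lambda^{-\theta}\cdot\|$. We also put $r:=\frac6{3+2\theta}$.

For uniqueness we assume only \eqref{0.f}. For non-uniqueness we assume that $q>q_\theta$, so in particular $q>4$, and that
\begin{equation}\label{1.f}
f=f_0+f_1,\quad f_0(u):=|u|^qu,\quad f_1\in C^2(\R),\quad \lim_{|u|\to\infty}\frac{f_1''(u)}{|u|^{q-1}}=0.
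\end{equation}
A positive coefficient in front of $f_0$ can be removed by scaling $u$. The change $u(t,x)=\lambda^{2/q}\tilde u(\lambda t,\lambda x)$ preserves the assumptions and replaces $\gamma$ by $\gamma\lambda^{2\theta-1}$. We therefore assume that $\gamma=1$, and also that $0\in\Omega$ and $f(0)=0$.

In the case $q>q_\theta$ we use the exponents
$$
b:=\frac2q,\qquad\nu:=\frac3{2\theta},\qquad\sigma:=\nu-2-2b,\qquad\beta:=\nu-1-b.
$$
The condition $q>q_\theta$ means exactly that $\sigma>0$. Moreover,
\begin{equation}\label{1.exp}
2<\nu<3,\qquad0<\sigma<1,\qquad\beta>1,\qquad b<\nu/3.
\end{equation}
For $\tau>0$, let $u^\tau(t,x):=\tau^bu(\tau t,\tau^{\nu/3}x)$. If $u$ solves \eqref{0.eq}, then $u^\tau$ solves
\begin{equation}\label{1.resc}
\Dt^2u+B\Dt u+\eb Au+f_\tau(u)=g_\tau\quad\text{in }\ \Omega_\tau:=\tau^{-\nu/3}\Omega.
\end{equation}
Here $A$ and $B$ refer to $\Omega_\tau$, and
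$$
\eb:=\tau^{2-1/\theta},\qquad f_\tau(u):=\tau^{b+2}f(\tau^{-b}u),\qquad g_\tau(x):=\tau^{b+2}g(\tau^{\nu/3}x).
$$
As $\tau\to0$, we have $\eb\to0$ and, uniformly in $u$,
\begin{equation}\label{1.low}
|(f_\tau-f_0)^{(l)}(u)|\le o(1)(1+|u|)^{q+1-l},\qquad l=0,1,2.
\end{equation}

We will often use the following scaling rules. The dilation $\varphi\mapsto\varphi^{1/\lambda}$ multiplies
\begin{itemize}
\item the $L^p$-norms of $\varphi$ and $\Dt\varphi$ by $\lambda^{\nu/p-b}$ and $\lambda^{\nu/p-b-1}$, respectively;
\item the quantities $\|\Dt\varphi\|^2$, $\eb\|\Nx\varphi\|^2$ and $\|\varphi\|_{q+2}^{q+2}$ by $\lambda^\sigma$, with $\eb$ changed accordingly;
\item the $H^{-\theta}_\Delta$-norm of any term of the equation by $\lambda^{(\sigma-1)/2}$, and its space-time integral by $\lambda^\beta$.
\end{itemize}

We also need estimates which do not depend on the domain. Let $P_t(x)$ be the kernel of $e^{-t\Lambda^{2\theta}}$, and let $P^\tau_t(x,x')$ be the kernel of $e^{-tB}$ in $\Omega_\tau$. The next lemma is proved in Appendix \ref{s6}.

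\begin{lemma}\label{Lem.op}
The following estimates hold in $\Omega_\tau$ with constants independent of $\tau$:
\begin{gather}
\|\varphi\|_{6/(3-2\theta)}\le C\|\varphi\|_{H^\theta_\Delta},\qquad \|R\|_{H^{-\theta}_\Delta}\le\|R\|_{\dot H^{-\theta}}\le C\|R\|_r,\label{1.sob}\\
0\le P_t^\tau(x,x')\le P_t(x-x')\le Ct\,(t^{\nu/3}+|x-x'|)^{-3-2\theta},\label{1.ker}\\
P_t(x-x')-P_t^\tau(x,x')\le C\dist(x',\partial\Omega_\tau)^{-3}.\label{1.conv}
\end{gather}
Moreover, $\|B\varphi-\Lambda^{2\theta}\varphi\|_{L^r(\Omega_\tau)}\to0$ as $\tau\to0$ for every $\varphi\in C_0^\infty(\R^3)$.
\end{lemma}

\section{Energy solutions}\label{s2}

In this section we define the class of solutions and recall how they are obtained.

\begin{Def}
A function $u$ is an energy solution of \eqref{0.eq} if, for every $T>0$,
\begin{equation}\label{2.reg}
\xi_u:=(u,\Dt u)\in L^\infty(0,T;\Cal E),\qquad\Dt u\in L^2(0,T;H^\theta_\Delta),
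\end{equation}
and \eqref{0.eq} holds in the sense of $H^{-2}_\Delta$-valued distributions.
\end{Def}

The function $t\mapsto\xi_u(t)$ is weakly continuous in $\Cal E$, so the initial data are well defined, see \cite{Lions}. By a standard mollification in time, the equation may be tested with any function having the regularity \eqref{2.reg}.

Let $\Pi_n$ be the orthoprojector onto the first $n$ eigenfunctions of $A$. The Galerkin system
\begin{equation}\label{2.gal}
\Dt^2u+B\Dt u+Au+\Pi_nf(u)=\Pi_ng,\qquad u=\Pi_nu,
\end{equation}
satisfies \eqref{0.energy}. Hence its solutions are global and depend continuously on the initial data.

\begin{prop}\label{Prop.gal}
Let \eqref{0.f} hold. Let $u_n$ solve \eqref{2.gal} for a sequence $n\to\infty$, and let $\xi_{u_n}(0)\to\xi$ in $\Cal E$. Then a subsequence converges in $C_{loc}([0,\infty),L^2)$ to an energy solution $u$ with $\xi_u(0)=\xi$, and
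\begin{equation}\label{2.ineq}
E(\xi_u(t))+\int_s^t\|B^{1/2}\Dt u\|^2\,dt'\le E(\xi_u(s)),\qquad t\ge s,
\end{equation}
for $s=0$ and for almost all $s>0$. In particular, such a solution exists for every $\xi\in\Cal E$.
\end{prop}

\begin{proof}
The energy bounds and the Aubin--Lions lemma give a subsequence such that $u_n\to u$ in $C([0,T],H^\theta_\Delta)$ and almost everywhere, and $\Dt u_n\to\Dt u$ in $L^2(0,T;L^2)$. The passage to the limit in the equation is standard \cite{Lions}, and \eqref{2.ineq} with $s=0$ follows by lower semicontinuity.

Now test the equations with $\varphi u_n$ and $\varphi u$, where $0\le\varphi\in C_0^\infty(0,\infty)$. We find that $\int\varphi\,[\|\Nx u_n\|^2+(f(u_n),u_n)]\,dt$ converges to the same expression for $u$. Both summands are lower semicontinuous, so each of them converges. Hence $u_n\to u$ strongly in $L^2_{loc}(H^1_0)\cap L^{q+2}_{loc}(L^{q+2})$. Along a further subsequence, $E(\xi_{u_n}(s))\to E(\xi_u(s))$ for almost all $s$, which gives \eqref{2.ineq}.

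The last assertion holds because finite combinations of eigenfunctions are dense in $\Cal E$.
\end{proof}

\section{Extra regularity and uniqueness}\label{s3}

In this section $q\le q_\theta$, which is equivalent to the embedding $H^{2\theta}_\Delta\subset L^{q+2}$. At the endpoint this embedding is not compact, and the argument of \cite{KZ} requires the equi-integrability of $|u(t)|^{q+2}$. We derive it from the energy equality, which in turn follows from half a derivative in time.

\begin{prop}\label{Prop.time}
Let \eqref{0.f} hold with $q\le q_\theta$. Let $u$ have the regularity \eqref{2.reg} on an open interval $I$ and solve
$$
\Dt^2u+Au+f(u)=g+G,\qquad G\in L^2(I;H^{-\theta}_\Delta).
$$
Then $\frac d{dt}E(\xi_u)=(G,\Dt u)$ in the sense of distributions on $I$.
\end{prop}

\begin{proof}
Adding a linear term to $f$ and changing $G$, we may assume that $f'\ge0$ and $g=0$. Let $\delta_hu(t):=u(t+h)-u(t)$. Fix $\varphi\in C_0^\infty(I)$ and put
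$$
X_h^2:=\|\Nx\delta_hu\|^2+(\delta_hf(u),\delta_hu),\qquad \Cal D(h):=\|\varphi\,\delta_h\Dt u\|_{L^2(L^2)}.
$$
The functions $X_h(t)$ are uniformly bounded. We claim that
\begin{equation}\label{3.half}
\Cal D(h)+\|\varphi X_h\|_{L^2}=o(h^{1/2}),\qquad h\to0.
\end{equation}

We test the equation for $\delta_hu$ with $\varphi^2\delta_hu$. Locally in $I$, we have $\delta_hu=O(h)$ in $L^2(H^\theta_\Delta)$, while $\delta_h\Dt u\to0$ in $L^2(H^\theta_\Delta)$ and $\delta_hG\to0$ in $L^2(H^{-\theta}_\Delta)$. Therefore
\begin{equation}\label{3.X}
\|\varphi X_h\|_{L^2}^2=\Cal D(h)^2+o(h).
\end{equation}
Next, $\delta_hf(u)=\Cal V\delta_hu$, where $\Cal V\ge0$ is bounded in $L^{(q+2)/q}$. The H\"older inequality gives
$$
\|\delta_hf(u)\|_{(q+2)/(q+1)}\le C(\Cal V\delta_hu,\delta_hu)^{1/2}.
$$
Using the embedding above and the inequality $2\theta>1$, we obtain
\begin{equation}\label{3.B}
\|B^{-1}\delta_h(Au+f(u))\|\le CX_h.
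\end{equation}

Let $\Pi$ be the spectral projector onto $\{B\le\alpha/h\}$, where $\alpha>0$ is small and fixed. For the high modes,
$$
\|\varphi(1-\Pi)\delta_h^2\Dt u\|_{L^2(L^2)}\le(h/\alpha)^{1/2}\|\varphi\,\delta_h^2\Dt u\|_{L^2(H^\theta_\Delta)}=o(h^{1/2}).
$$
For the low modes, we write
$$
\delta_h^2\Dt u(t)=\int_0^h\delta_h(G-Au-f(u))(t+s)\,ds.
$$
The contribution of $G$ is $o(h^{1/2})$. By \eqref{3.B}, the remaining one is at most $C\alpha\|\varphi X_h\|_{L^2}+O(h)$, where the term $O(h)$ comes from shifting $\varphi$. Since $2\delta_h=\delta_{2h}-\delta_h^2$, these estimates and \eqref{3.X} yield
$$
2\Cal D(h)\le\Cal D(2h)+C\alpha\Cal D(h)+o(h^{1/2}).
$$
For $C\alpha\le\frac12$, the function $\psi(h):=h^{-1/2}\Cal D(h)$ thus satisfies $\psi(h)\le\frac{2\sqrt2}3\psi(2h)+o(1)$. Hence $\psi(h)\to0$, and \eqref{3.half} follows.

Now we test the equation with $\varphi(t)\frac{u(t+h)-u(t-h)}{2h}$ and let $h\to0$. After a shift of the time variable, the linear terms converge to the required limits. The nonlinear term equals
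$$
\frac1{2h}\int\varphi(t)\big(f(u(t))+f(u(t+h)),\delta_hu\big)\,dt+o(1).
$$
Since $f$ is monotone,
$$
\big|\tfrac12(f(u(t))+f(u(t+h)))\delta_hu-\delta_hF(u)\big|\le\tfrac12\delta_hf(u)\,\delta_hu.
$$
By \eqref{3.half}, applied with a cut-off equal to one on the support of $\varphi$, the nonlinear term therefore tends to $-\int\varphi'(F(u),1)\,dt$. The proposition is proved.
\end{proof}

We can now state the main result of the section. It is new for $q=q_\theta$.

\begin{theorem}\label{Th.uni}
Let \eqref{0.f} hold with $q\le q_\theta$. Then, for every $\xi\in\Cal E$, problem \eqref{0.eq} has exactly one energy solution with $\xi_u(0)=\xi$. It belongs to $C([0,\infty),\Cal E)$ and satisfies \eqref{2.ineq} with equality for all $t\ge s\ge0$.
\end{theorem}

\begin{proof}
Let $u$ be any energy solution with data $\xi=(u_0,u_1)$. Let $u^*$ be a solution from Proposition \ref{Prop.gal} with data $(u_0,-u_1)$, and set $u(t):=u^*(-t)$ for $t<0$. The extended function satisfies Proposition \ref{Prop.time} with $G=-\operatorname{sgn}(t)B\Dt u$. Hence $E(\xi_u(t))$ agrees almost everywhere with a continuous function. By \eqref{2.ineq} for $u^*$ and lower semicontinuity, the value of this function at $t=0$ is $E(\xi)$.

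Thus \eqref{2.ineq} holds with equality for $s=0$ and almost all $t$. Any moment can serve as the initial one, so the equality holds for all $s$ and $t$. Together with weak continuity, this gives $\xi_u\in C([0,\infty),\Cal E)$.

Let $w$ be the difference of two solutions with the same data. Then
$$
\Dt^2w+B\Dt w+Aw+\Cal Vw=Lw,
$$
where $L$ is a constant and $\Cal V\ge0$. Both trajectories are compact in $L^{q+2}$ on $[0,T]$. So, for every $\alpha>0$, we have $\Cal V\le C_\alpha+\Cal V_\alpha$ with $\|\Cal V_\alpha(t)\|_{(q+2)/q}\le\alpha$.

Since $\Dt^2w\in L^2(0,T;H^{-2\theta}_\Delta)$, we may follow \cite{KZ} and test the equation with $B^{-1}\Dt w+\frac12w$. The functional
$$
\Phi:=\tfrac12\|B^{-1/2}\Dt w\|^2+\tfrac12\|A^{(1-\theta)/2}w\|^2+\tfrac12(\Dt w,w)+\tfrac14\|B^{1/2}w\|^2
$$
is equivalent to $\|\Dt w\|^2_{H^{-\theta}_\Delta}+\|w\|^2_{H^\theta_\Delta}$, and
$$
\Phi'+\tfrac12\|\Dt w\|^2+\tfrac12(\Cal Vw,w)\le|(\Cal Vw,B^{-1}\Dt w)|+C\Phi.
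$$
The first term on the right is at most
$$
\tfrac12(\Cal Vw,w)+\tfrac12(\Cal V,|B^{-1}\Dt w|^2)\le\tfrac12(\Cal Vw,w)+C\alpha\|\Dt w\|^2+CC_\alpha\Phi.
$$
For small $\alpha$, the Gronwall inequality gives $\Phi\equiv0$, and the theorem is proved.
\end{proof}

\section{Microstructure as an external force}\label{s4}

From now on, $q>q_\theta$. In this section we work in $\R^3$ with the limit of equation \eqref{1.resc} as $\tau\to0$. We show that adding a suitable function $M$ to a given smooth function $\bar u$ has the same effect as applying a prescribed force.

\begin{prop}\label{Prop.force}
Let $D$ be a ball, $\bar u\in C_0^\infty((0,\infty)\times D)$ and $\eta\in(0,1)$. Let $G:(0,\infty)\to L^r(D)$ be continuous with compact support. Then there exist $a,c_1,\dots,c_{l_0}\in C_0^\infty(D)$ such that the function
\begin{equation}\label{4.M}
M(t,x):=a(x)\cos(kx_1)+\sum_{l=1}^{l_0}e^{-lt}c_l(x)
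\end{equation}
has the following properties. For all $k$ and all $t\ge0$,
\begin{equation}\label{4.small}
\|M(t)\|_q\le\eta,\qquad\|\Dt M(t)\|_{3q}\le\eta e^{-t}.
\end{equation}
For every $T>0$, all sufficiently large $k$ and all $t\in[0,T]$,
\begin{equation}\label{4.res}
\|\Dt^2M+\Lambda^{2\theta}\Dt M+f_0(\bar u+M)-f_0(\bar u)+G\|_{\dot H^{-\theta}}\le\eta e^{-t}.
\end{equation}
\end{prop}

\begin{proof}
The function $e^tG(t)$ is a continuous function of $e^{-t}\in[0,1]$. By the Weierstrass theorem and \eqref{1.sob}, it suffices to treat
$$
G=\sum_{l=1}^{l_0}e^{-lt}g_l(x),\qquad g_l\in C_0^\infty(D).
$$
We use a large parameter $Y$ and a small parameter $d$, and define $\rho$ by
\begin{equation}\label{4.rho}
Y\rho^{3-2\theta}=d^3.
\end{equation}
For fixed $Y$, we have $s:=\rho/d\to0$ as $d\to0$. The constants $C$ in this proof do not depend on $Y$ or $d$.

\emph{Step 1. A single inclusion.} Let $\chi$ be the multiple of $\exp(-1/(1-|x|^2))\one_{|x|<1}$ with integral one. Let $\Psi:=\Lambda^{-2\theta}\chi$. This function is smooth, and $0<\Psi\le C(1+|x|)^{2\theta-3}$. Take a cut-off $\zeta$ which equals one near the origin and is supported in $\{|x|<\frac1{2l_0+2}\}$. Put
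$$
\Theta(x):=Y\zeta(x/d)\Psi(x/\rho).
$$
With $\chi_s:=s^{-3}\chi(\cdot/s)$, relation \eqref{4.rho} gives $Y\Psi(x/\rho)=d^{2\theta}(\Lambda^{-2\theta}\chi_s)(x/d)$. Therefore
\begin{equation}\label{4.Theta}
\Lambda^{2\theta}\Theta=Y\rho^{-2\theta}\chi(x/\rho)-\Xi_s(x/d),\qquad \Xi_s:=\Lambda^{2\theta}[(1-\zeta)\Lambda^{-2\theta}\chi_s].
\end{equation}
For small $s$, the function in square brackets is bounded in $C^2(\R^3)$. Also, $\Xi_s=\chi_s-\Lambda^{2\theta}[\zeta\Lambda^{-2\theta}\chi_s]$, where $\zeta\Lambda^{-2\theta}\chi_s$ has a fixed compact support and is bounded in $L^1$. Hence
\begin{equation}\label{4.Xi}
|\Xi_s(x)|\le C(1+|x|)^{-3-2\theta},\qquad\int\Xi_s\,dx=1.
\end{equation}

\emph{Step 2. The array of inclusions.} Let $\Cal L_l$ be the set of points of the lattice $d\big(\mathbb Z^3+(\frac l{l_0+1},0,0)\big)$ at which $g_l\ne0$. Define
$$
c_l:=-\frac1l\sum_{z\in\Cal L_l}g_l(z)\Theta(x-z),\qquad
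W:=\rho^{-2\theta}\sum_{l=1}^{l_0}\sum_{z\in\Cal L_l}l\,\frac\chi\Psi\Big(\frac{x-z}\rho\Big).
$$
For small $d$, the supports of all the functions $\Theta(\cdot-z)$ are disjoint and lie in $D$. By \eqref{4.Theta},
\begin{equation}\label{4.cell}
-l\Lambda^{2\theta}c_l+Wc_l=-g_{l,d},\qquad g_{l,d}:=\sum_{z\in\Cal L_l}g_l(z)\,\Xi_s\Big(\frac{x-z}d\Big).
\end{equation}
By \eqref{4.Xi}, the functions $g_{l,d}$ are bounded in $L^1\cap L^\infty$. Their Fourier transforms converge pointwise to that of $g_l$, by the convergence of Riemann sums. Consequently,
\begin{equation}\label{4.gl}
\|g_{l,d}-g_l\|_{\dot H^{-\theta}}\to0,\qquad d\to0.
\end{equation}
Moreover, $|c_l|\le CY$ and $\|c_l\|_1\le Cd^{2\theta}$. So, for fixed $Y$,
\begin{equation}\label{4.c}
\|c_l\|_p\to0\quad\text{as }d\to0,\qquad 1\le p<\infty.
\end{equation}

Let $Z$ be the union of the balls of radius $\rho$ centered at the points of all the sets $\Cal L_l$. Put $W_0:=\rho^{-2\theta}\one_Z$, so that $0\le W\le CW_0$. By \eqref{4.rho}, $\|W_0\|_1\le C/Y$. Estimating the nearest ball and the remaining ones separately, we get
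$$
\Lambda^{-2\theta}W_0\le C(1+\rho^{3-2\theta}d^{-3})\le C.
$$
Since the Riesz kernel is positive, it follows that
\begin{equation}\label{4.W}
|R|\le W_0\quad\Longrightarrow\quad\|R\|_{\dot H^{-\theta}}\le CY^{-1/2}.
\end{equation}

\emph{Step 3. The averaged equation.} Let
$$
\bar f(a,y):=\frac1{2\pi}\int_0^{2\pi}f_0(a\cos\phi+y)\,d\phi,\qquad a\ge0.
$$
Then $\bar f(a,0)=0$ and $\partial_y\bar f(a,0)=\kappa_qa^q$ with $\kappa_q>0$. We choose $a:=(W/\kappa_q)^{1/q}$, which is smooth by the choice of $\chi$. The elementary inequality
\begin{equation}\label{4.el}
|f_0'(y_1+y_2)-f_0'(y_1)-f_0'(y_2)|\le C(|y_1|^{q-1}|y_2|+|y_1||y_2|^{q-1})
\end{equation}
implies that
$$
|\bar f(a,y)-Wy-f_0(y)|\le C(a^{q-1}y^2+a|y|^q).
$$
Put $c:=\sum_le^{-lt}c_l$ and $y:=\bar u+c$. By \eqref{4.cell},
\begin{multline*}
\Dt^2c+\Lambda^{2\theta}\Dt c+\bar f(a,y)-f_0(\bar u)+G=\sum_le^{-lt}(g_l-g_{l,d})+\Dt^2c\\
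+[f_0(\bar u+c)-f_0(\bar u)]+W\bar u+[\bar f(a,y)-Wy-f_0(y)].
\end{multline*}
We estimate the right-hand side in $\dot H^{-\theta}$, with $Y$ fixed and $d\to0$. The first three terms are $o(1)e^{-t}$ by \eqref{4.gl} and \eqref{4.c}. The fourth is at most $CY^{-1/2}e^{-t}$ by \eqref{4.W}. Since $|y|\le CYe^{-t}$ and $a\le C\rho^{-2\theta/q}\one_Z$, the last term is bounded pointwise by $C_Y\rho^{2\theta/q}W_0e^{-t}$. So it is also $o(1)e^{-t}$.

We fix $Y$ large and then $d$ small, so that the sum of these norms is at most $\frac12\eta e^{-t}$. Since $\|a\|_q^q\le C/Y$, this choice and \eqref{4.c} also ensure \eqref{4.small}.

\emph{Step 4. Freezing.} The first term of \eqref{4.M} does not depend on time, so it enters \eqref{4.res} only through $f_0$. The difference
$$
f_0(a\cos(kx_1)+y(t))-\bar f(a,y(t))
$$
is bounded, supported in $D$, and Lipschitz in $t$ uniformly in $k$. It tends weakly to zero as $k\to\infty$. Therefore it tends to zero in $\dot H^{-\theta}$, uniformly on $[0,T]$. This gives \eqref{4.res} and finishes the proof.
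\end{proof}

\begin{remark}\label{Rem.k}
The norms $\|M(t)\|_\infty$ and $\|\Dt M(t)\|_\infty$ are large, but they are bounded independently of $t$ and $k$. Thus the microstructure can be kept frozen for as long as we wish without increasing its kinetic or potential energy. Its gradient energy does depend on $k$, but in \eqref{1.resc} it carries the small factor $\eb$.
\end{remark}

\section{Non-uniqueness in the supercritical case}\label{s5}

The following theorem is the main result of the paper.

\begin{theorem}\label{Th.non}
Let $\frac12<\theta<\frac34$, $q>q_\theta$ and $g\in L^2(\Omega)$, and let $f$ satisfy \eqref{1.f}. Then there is a dense set of $\xi\in\Cal E$ with the following property. For every $T>0$, problem \eqref{0.eq} has a continuum of energy solutions with $\xi_u(0)=\xi$ which are pairwise distinct on $[0,T]$ and satisfy \eqref{2.ineq}. The data $\xi$ are $C^\infty$-smooth outside a single point.
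\end{theorem}

We fix a pair $\xi^0=(u^0_0,u^0_1)$ of functions from $C_0^\infty(\Omega\setminus\{0\})$. Such pairs are dense in $\Cal E$, and we will construct $\xi$ arbitrarily close to $\xi^0$.

The parameters are chosen in the following order: a large ratio of scales $K\ge16$, a small amplitude $\delta$, the pulse, the microstructure, and finally a small initial scale $\tau_0$. We put $\eta:=\delta^3$. The constants $c,C,C_1,C_2$ depend only on $\theta$ and $q$. The constants $C_*$ may also depend on $K$, but on none of the later choices.

\subsection*{The pulse and the microstructure}
Let $D$ be a fixed ball in $\{1<|x|<2\}$, and let
$$
\Gamma(x):=\int_0^1P_t(x)\,dt,\qquad\omega:=K^{-\beta-1}.
$$
The function $\Gamma$ is positive and continuous on $\overline D$. Fix non-zero functions $\mu\in C_0^\infty(0,1)$ and $\psi\in C_0^\infty(D)$, and set
$$
\bar u(t,x):=\alpha\,\mu\Big(\frac{t-1}\omega\Big)\psi(x)\cos(k_0x_1),\qquad V:=f_0'(\bar u).
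$$
Here $\alpha>0$ is determined by the first relation in
\begin{equation}\label{5.V}
\iint V\Gamma\,dx\,dt=3K^\beta,\qquad\int\|V(t)\|_\infty\,dt\le CK^\beta,\qquad|\bar u|+|\Dt\bar u|\le C_*.
\end{equation}
The two inequalities hold uniformly for large $k_0$.

The force needed to produce this pulse is $\bar g:=\Dt^2\bar u+\Lambda^{2\theta}\Dt\bar u+f_0(\bar u)$. Outside $D$ it equals $\Lambda^{2\theta}\Dt\bar u$. By the Riemann--Lebesgue lemma and dominated convergence, it tends to zero in $L^r(\R^3\setminus D)$ as $k_0\to\infty$. We fix $k_0$ so that the $\dot H^{-\theta}$-norm of this outer part is at most $\eta e^{-t}$.

We now apply Proposition \ref{Prop.force} with $G=\bar g\one_D$. By Remark \ref{Rem.k}, we can choose an integer $N\ge1$, independent of $k$, such that
\begin{equation}\label{5.N}
K^{-N\sigma}\big(\|\Dt M(t)\|^2+\|M(t)\|_{q+2}^{q+2}+1\big)\le\eta,\qquad t\ge0.
\end{equation}
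Then we fix $k$ so that \eqref{4.res} holds on $[0,2K^N]$. The function $\hat U:=\bar u+M$ is now fixed. By \eqref{1.low} and Lemma \ref{Lem.op}, for $\tau\le\tau_0\ll1$ we have in $\Omega_\tau$
\begin{gather}
\|\Dt^2\hat U+B\Dt\hat U+\eb A\hat U+f_\tau(\hat U)\|_{H^{-\theta}_\Delta}\le3\eta e^{-t},\qquad 0\le t\le2K^N,\label{5.res}\\
\eb\le\eta,\qquad\eb\|\Nx M(t)\|^2\le1,\label{5.eps}\\
|(f_\tau-f_0)^{(l)}(\bar u+z)|\le\eta(1+|z|^{q+1-l}),\qquad l=1,2,\quad z\in\R.\label{5.low}
\end{gather}

\subsection*{The initial data and their approximations}
Let $\tau_j:=\tau_0K^{-j}$. For $j\ge0$, define $\bar u_j$ and $M_j$ by $\bar u_j^{\tau_j}=\bar u$ and $M_j^{\tau_j}=M$. Put also $M_{-1}:=u_0^0+tu_1^0$. For small $\tau_0$, the functions $M_j$, $j\ge-1$, have disjoint supports in $\Omega$. Our initial data are
\begin{equation}\label{5.xi}
\xi:=\sum_{j=-1}^\infty\xi_{M_j}(0).
\end{equation}
For $j\ge0$, the energy of the $j$th term is $O(\tau_j^\sigma)$. Since $\sigma>0$, the series converges in $\Cal E$, and $\xi\to\xi^0$ as $\tau_0\to0$.

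Fix $\varphi\in C_0^\infty(D)$ with $\varphi\ge0$ and $\int\varphi\,dx=1$. For an integer $J\ge0$ and $s\in[-\delta,\delta]$, let
$$
\xi_{J,s}:=\sum_{j=-1}^J\xi_{M_j}(0)+(0,v_0),\qquad v_0(x):=-s\,\tau_{J+1}^{-b-1}\varphi(\tau_{J+1}^{-\nu/3}x).
$$
Then $\xi_{J,s}\to\xi$ in $\Cal E$ as $J\to\infty$, uniformly in $s$. Let $u$ be the solution of the Galerkin system \eqref{2.gal} with data $\Pi_n\xi_{J,s}$. The number $n$ will be taken large depending on $J$. We will show that the tiny seed $v_0$ controls $u$ at all larger scales.

We divide the time into \emph{stages}. The stage $j<J$ is the interval $[2\tau_{j+1},2\tau_j]$, and the stage $J$ is $[0,2\tau_J]$. Thus $j$ decreases as time goes on. On the stage $j$ we set
$$
\Cal M:=\sum_{i=-1}^{\min(J,\,j+N)}M_i,\qquad U:=\bar u_j+\Cal M,\qquad w:=u-U.
$$
In other words, each microstructure is removed from $U$ after $N$ further stages, when its energy has become negligible. We make no attempt to follow it afterwards. Finally, we define $v$ and $y$ by
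\begin{equation}\label{5.v}
\Dt v+Bv=-\sum_{i=0}^Jf_0'(\bar u_i)w,\qquad v(0)=v_0,\qquad y:=\Dt w-v.
\end{equation}
The function $v$ is continuous in time, while $w$ and $y$ may jump between the stages.

When working on the stage $j$, we rescale everything with $\tau=\tau_j$ and keep the same letters. The stage then becomes the interval $Q_j=[2/K,2]$, or $Q_J=[0,2]$. In these units, the $i$th piece is the dilation of $\bar u+M$ by $\lambda=K^{j-i}$, and the source in \eqref{5.v} on $Q_j$ is $S_j:=Vw$. The \emph{signal} of the stage is the number
$$
m_j:=\iint S_j\,dx\,dt.
$$
We regard the seed as the source $S_{J+1}=s\varphi(x)$ concentrated at $t=0$, so that $m_{J+1}=s$. The error is measured by
$$
e(t):=\|y\|^2+\eb\|\Nx w\|^2+\int\varrho^qw^2\,dx,\qquad\varrho:=|\Cal M|+|w|,
$$
and by
$$
\Cal X_j(T):=\sup_{t\in Q_j,\ t\le T}e(t)+\int_{Q_j\cap\{t\le T\}}\|B^{1/2}y\|^2\,dt.
$$

The Galerkin approximation produces three errors: $w(0)$, $y(0)$, and the quantity
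$$
\Cal R_n:=\big((1-\Pi_n)(f_\tau(u)-g_\tau),y\big)=-\big(f_\tau(u)-g_\tau,(1-\Pi_n)(\Dt U+v)\big).
$$
For fixed $J$, they tend to zero as $n\to\infty$, uniformly in $s$ and $t$. Indeed, the data are bounded in $H^2_\Delta$, so $w(0)$ and $y(0)$ tend to zero in $H^1_0\cap L^\infty$. By the energy equality, $f_\tau(u)$ is bounded in $L^1$ and the source in \eqref{5.v} is bounded in $H^1_0$. Since
\begin{equation}\label{5.smooth}
\|A^{1/2}e^{-tB}\|_{L^2\to L^2}\le Ct^{-\nu/3},\qquad\nu/3<1,
\end{equation}
the function $v$ is bounded in $H^2_\Delta$. Hence $(1-\Pi_n)(\Dt U+v)\to0$ in $L^\infty$. We take $n$ so large that $|\Cal R_n|$, $e(0)$ and $\|w(0)\|+\|w(0)\|_3$ are at most $\eta$ in the units of every stage.

\subsection*{Estimates on one stage}
We begin with the function $U$ and its residual
$$
R:=\Dt^2U+B\Dt U+\eb AU+f_\tau(U)-g_\tau.
$$

\begin{lemma}\label{Lem.U}
If $\tau_0$ is small, then for $t\in Q_j$
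$$
\|R\|_{H^{-\theta}_\Delta}+\|\Dt\Cal M\|_{3q}^q+\int\frac{|\Cal M|^q\,dx}{(1+|x|)^6}+\big\||\Cal M|+|\Dt\Cal M|\big\|_{L^3(D)}\le C_*\eta.
$$
\end{lemma}

\begin{proof}
On $D$ we have $\Cal M=M$, so the last term is covered by \eqref{4.small}. The pieces have disjoint supports, $f_\tau(0)=0$, and $\bar u_i=0$ on the stage $j$ for $i\ne j$. Therefore the other three terms can be estimated piece by piece.

A piece with $i\ge0$ has $\lambda=K^{j-i}\ge K^{-N}$, so its own time $t/\lambda$ does not exceed $2K^N$. It is supported in $\{|x|\ge\lambda^{\nu/3}\}$. By \eqref{5.res}, \eqref{4.small} and the scaling rules, its three contributions are at most
$$
3\eta\lambda^{(\sigma-1)/2}e^{-t/\lambda},\qquad\eta\lambda^{\nu/3-q-2}e^{-t/\lambda},\qquad\eta\lambda^{\nu-2}(1+\lambda^{\nu/3})^{-6}.
$$
The sums over $\lambda\ge1$ converge by \eqref{1.exp}. The values $\lambda<1$ occur only for $j<J$. In that case $t\ge2/K$, and the corresponding sums are also at most $C_*\eta$.

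Finally, $M_{-1}$ and $g$ contribute $O(\tau_j^{(1-\sigma)/2})$, $O(\tau_j^{q+2-\nu/3})$ and $O(\tau_j^2)$, which are less than $\eta$ for small $\tau_0$.
\end{proof}

The next lemma shows that each pulse amplifies the signal of the preceding one, provided that the error is small.

\begin{lemma}\label{Lem.lin}
Let $K$ be large, and let $\delta$ and $\tau_0$ be small. Assume that $|m_i|\le\delta$ for $j<i\le J+1$, that $\Cal X_i(2)\le\delta^{5/2}$ for $j<i\le J$, and that $\Cal X_j(T)\le\delta^{5/2}$ for some $T\in Q_j$. Then, for $t\in Q_j$ with $t\le T$,
\begin{gather}
|v|\le C_*\delta(1+|x|)^{-3},\qquad\|\Nx v\|\le C_*\delta,\label{5.vest}\\
\|w\|+\|w\|_3\le C_*\delta.\label{5.west}
\end{gather}
If $T=2$, then also
\begin{equation}\label{5.amp}
|m_j+3m_{j+1}|\le\delta.
\end{equation}
\end{lemma}

\begin{proof}
We argue by downward induction on $j$. Along the way we prove that $\|S_j\|_{L^1}\le C_1\delta$ if $T=2$, where the constant $C_1\ge1$ is specified below. The total mass of $S_{J+1}$ satisfies this bound.

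Write $\|\cdot\|_\circ:=\|\cdot\|+\|\cdot\|_3$. A dilation by $\lambda\le1$ multiplies this norm by at most $\lambda^{\nu/3-b}$, and the exponent is positive. We have
\begin{equation}\label{5.wrep}
w(t)=w(0)+\int_0^tv\,dt'+\int_0^ty\,dt'+w_{old}.
\end{equation}
Here $w_{old}$ is the sum of the discarded pieces, each taken at the moment of its removal. It vanishes on $D$, and $\|w_{old}\|_\circ\le C\eta$ by \eqref{4.small}. By \eqref{1.sob}, $\|y\|_\circ\le C(\|y\|+\|B^{1/2}y\|)$. Summing over the stages, we obtain
\begin{equation}\label{5.y}
\|w(0)\|_\circ+\int_0^T\|y\|_\circ\,dt\le C\delta^{5/4}.
\end{equation}

The integral $\int_0^tv\,dt'$ is the response to the sources $-S_i$, $i\ge j$, given by the kernel $\Cal G_t:=\int_0^tP^\tau_{t'}\,dt'$. Let $x\in D$, $1\le t\le1+\omega$ and $t\le T$. In the present units, the source $S_{j+l}$ with $l\ge1$ is supported in
$$
\{0\le t'\le\tfrac3{2K},\ |x'|\le2K^{-\nu/3}\},
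$$
and its mass is multiplied by $K^{-l\beta}$. On this set, $|\Cal G_{t-t'}(x,x')-\Gamma(x)|\le\varkappa$. By \eqref{1.ker} and \eqref{1.conv}, the number $\varkappa$ is as small as we wish if $K$ is large and $\tau_0$ is small.

Let $\mathsf w$ be the supremum of $\|w(t)\|_{L^3(D)}$ over the times under consideration (zero if there are none). Since $\|\Cal G_t\|_{L^3\to L^3}\le t$, the response to $S_j$ itself is at most $C\omega K^\beta\mathsf w=CK^{-1}\mathsf w$ in $L^3$. Thus \eqref{5.wrep} and \eqref{5.y} give
\begin{multline}\label{5.key}
\|w(t)+K^{-\beta}m_{j+1}\Gamma\|_{L^3(D)}\\
\le CC_1(\varkappa+K^{-\beta})K^{-\beta}\delta+CK^{-1}\mathsf w+C\delta^{5/4}.
\end{multline}
Suppose that $C_1(\varkappa+K^{-\beta})\le1$, $CK^{-1}\le\frac12$ and $\delta^{1/4}\le K^{-\beta}$. Then
\begin{equation}\label{5.wD}
\mathsf w\le CK^{-\beta}\delta,
\end{equation}
with $C$ independent of $C_1$. For $T=2$, this and \eqref{5.V} give $\|S_j\|_{L^1}\le C\delta$, and we take $C_1$ to be this constant. Multiplying the function in \eqref{5.key} by $V$, integrating and using \eqref{5.V}, we find
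$$
|m_j+3m_{j+1}|\le C\big(C_1(\varkappa+K^{-\beta})+K^{-1}+K^\beta\delta^{1/4}\big)\delta.
$$
For large $K$ and small $\delta$ and $\tau_0$, this proves \eqref{5.amp} and justifies the suppositions above.

We turn to \eqref{5.vest}. If $j<J$, the earlier sources have total mass at most $C\delta$ and are supported in $\{|x'|\le1\}$. They stop acting at least $\frac1{2K}$ before $Q_j$ begins. So their contribution satisfies \eqref{5.vest} by \eqref{1.ker} and \eqref{5.smooth}. If $j=J$, the same is true for $e^{-tB}v_0$, because $\varphi$ is smooth and compactly supported.

The current source is supported in $D$, and $\|S_j(t)\|_3\le C_*\delta$ by \eqref{5.wD}. Its contribution satisfies \eqref{5.vest} by \eqref{1.ker}, \eqref{5.smooth} and the integrable bound $\|P_t\|_{3/2}\le Ct^{-\nu/3}$.

The constant in \eqref{5.vest} is the same on all stages. Summing over them as in \eqref{5.y}, we get $\int_0^T\|v\|_\circ\,dt\le C_*\delta$. Now \eqref{5.west} follows from \eqref{5.wrep}.
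\end{proof}

It remains to show that the error is not amplified along with the signal. This is the purpose of subtracting $v$: it removes the part of the nonlinearity which is linear in $w$.

\begin{lemma}\label{Lem.err}
Let $K$ be large, and let $\delta$ and $\tau_0$ be small. If $|m_i|\le\delta$ for $j<i\le J+1$, then $\Cal X_j(2)\le\delta^{5/2}$.
\end{lemma}

\begin{proof}
By induction, we may assume the assertion for the earlier stages. We first estimate $e$ at the left endpoint $t_0$ of $Q_j$. If $j=J$, then $e(t_0)\le\eta$.

Let $j<J$. The change of units multiplies $e$ by $K^{-\sigma}$. In addition, the piece $M_*:=M_{j+N+1}$ may be discarded, which replaces $w$ by $w+M_*$ and $y$ by $y+\Dt M_*$. On the support of $M_*$, the new value of $\varrho^qw^2$ is
$$
|w+M_*|^{q+2}\le C(|w|^{q+2}+|M_*|^{q+2}).
$$
By \eqref{5.N} and \eqref{5.eps}, the energy of $M_*$ is at most $\eta$. Hence, in all cases,
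\begin{equation}\label{5.start}
e(t_0)\le CK^{-\sigma}\delta^{5/2}+C\eta.
\end{equation}

Suppose now that $\Cal X_j(T)\le\delta^{5/2}$ for some $T\in Q_j$, so that \eqref{5.vest} and \eqref{5.west} hold. The function $y$ solves
$$
\Dt y+By+\eb Aw+f_\tau(U+w)-f_\tau(U)-Vw=-R+(1-\Pi_n)(f_\tau(u)-g_\tau).
$$
Multiplying by $y=\Dt w-v$, we obtain
\begin{equation}\label{5.id}
\Cal H'+\|B^{1/2}y\|^2=-(R,y)+\eb(\Nx w,\Nx v)+\int(\Cal N_1+\Cal N_2)\,dx+\Cal R_n,
\end{equation}
where $\Cal H:=\frac12\|y\|^2+\frac\eb2\|\Nx w\|^2+\int\Cal N_0\,dx$ and
\begin{align*}
\Cal N_0&:=w^2\int_0^1(1-z)[f_\tau'(U+zw)-V]\,dz,\\
\Cal N_1&:=vw\int_0^1[f_\tau'(U+zw)-V]\,dz,\\
\Cal N_2&:=w^2\int_0^1(1-z)[\Dt U\,f_\tau''(U+zw)-\Dt\bar u\,f_0''(\bar u)]\,dz.
\end{align*}

We estimate these three densities pointwise. Recall that $U=\bar u+\Cal M$ and $|\Cal M+zw|\le\varrho$. By \eqref{4.el} and \eqref{5.low},
$$
|f'_\tau(U+zw)-V-f_0'(\Cal M+zw)|\le C_*(\varrho+\varrho^{q-1})\one_D+\eta(1+\varrho^q).
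$$
By homogeneity, $\int_0^1(1-z)f_0'(\Cal M+zw)\,dz$ is comparable with $\varrho^q$. Also, $\varrho^{q-1}$ is bounded by an arbitrarily small multiple of $\varrho^q$ plus a multiple of $\varrho$. Therefore
\begin{equation}\label{5.N0}
c\varrho^qw^2-C_*(\varrho\one_D+\eta)w^2\le\Cal N_0\le C\varrho^qw^2+C_*(\varrho\one_D+\eta)w^2.
\end{equation}
In the same way, $|\Cal N_1|\le C_*(\varrho^q+\varrho\one_D+\eta)|v||w|$. Since $|w|^{q+2}\le\varrho^qw^2$, the Young inequality gives
\begin{equation}\label{5.N1}
|\Cal N_1|\le\varrho^qw^2+C_*\big(|\Cal M|^qv^2+|v|^{q+2}+(\varrho\one_D+\eta)(v^2+w^2)\big).
\end{equation}
The square bracket in $\Cal N_2$ equals
$$
\Dt\bar u\,[f''_\tau(U+zw)-f_0''(\bar u)]+\Dt\Cal M\,f_\tau''(U+zw).
$$
Its modulus is at most $C_*(\varrho+\varrho^{q-1}+\eta)\one_D+C_*|\Dt\Cal M|(\one_D+\varrho^{q-1}+\eta)$. Hence
\begin{equation}\label{5.N2}
|\Cal N_2|\le\varrho^qw^2+C_*\big((\varrho+|\Dt\Cal M|)\one_D+|\Dt\Cal M|^q+\eta\big)w^2.
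\end{equation}

Every term carrying the factor $C_*$ in \eqref{5.N0}--\eqref{5.N2} has integral at most $C_*\delta^3$. Indeed, by \eqref{5.vest}, \eqref{5.west}, Lemma \ref{Lem.U} and the H\"older inequality,
\begin{gather*}
\int_D(\varrho+|\Dt\Cal M|)(v^2+w^2)\,dx\le C_*(\delta+\eta)\delta^2,\qquad\int|v|^{q+2}\,dx\le C_*\delta^3,\\
\int\big(|\Cal M|^qv^2+|\Dt\Cal M|^qw^2+\eta(v^2+w^2)\big)\,dx\le C_*\eta\delta^2.
\end{gather*}
The quantities $\|R\|^2_{H^{-\theta}_\Delta}$, $\eb\|\Nx v\|^2$ and $|\Cal R_n|$ are also at most $C_*\delta^3$. Thus \eqref{5.id} yields
$$
\Cal H'+\tfrac12\|B^{1/2}y\|^2\le Ce+C_*\delta^3,\qquad ce-C_*\delta^3\le\Cal H\le Ce+C_*\delta^3.
$$
It is essential that $c$ and $C$ do not depend on $K$. The length of $Q_j$ is at most $2$, so the Gronwall inequality and \eqref{5.start} give
$$
\Cal X_j(T)\le(C_2K^{-\sigma}+C_*\delta^{1/2})\delta^{5/2}.
$$
Since $\sigma>0$, we can fix $K$ and then $\delta$ so that this bound and the right-hand side of \eqref{5.start} are both at most $\frac12\delta^{5/2}$. The function $\Cal X_j$ is continuous, so the bound extends to $T=2$. The lemma is proved.
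\end{proof}

\begin{proof}[Proof of Theorem \ref{Th.non}]
Fix $J$ and $n=n(J)$ as above. The signals $m_j$ are continuous functions of $s$. We construct nested closed intervals
$$
[-\delta,\delta]=I_{J+1}\supset I_J\supset\dots\supset I_0
$$
such that $|m_j|\le\delta$ on $I_j$ and $m_j$ takes both values $\pm\delta$ at the endpoints of $I_j$.

This is true for $m_{J+1}(s)=s$. Suppose that $I_{j+1}$ has been constructed. By Lemmas \ref{Lem.lin} and \ref{Lem.err}, inequality \eqref{5.amp} holds on $I_{j+1}$. So $m_j\le-2\delta$ at one of its endpoints and $m_j\ge2\delta$ at the other. The required subinterval $I_j$ exists by continuity.

Now let $T>0$, choose $j\ge0$ with $2\tau_j\le T$, and take any $m\in[-\delta,\delta]$. For every $J\ge j$ there is $s_J\in I_j$ with $m_j(s_J)=m$. Taking $n(J)$ large enough from the outset, we may assume that $n(J)\to\infty$ and $\Pi_{n(J)}\xi_{J,s_J}\to\xi$ in $\Cal E$.

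By Proposition \ref{Prop.gal}, a subsequence of the corresponding Galerkin solutions converges to an energy solution $u$ with $\xi_u(0)=\xi$ which satisfies \eqref{2.ineq}. Passing to the limit in the definition of $m_j$, we get
$$
\int_1^{1+\omega}\!\!\int_DV\,(u^{\tau_j}-\bar u-M)\,dx\,dt=m.
$$
Hence different values of $m$ give solutions which differ on $[0,T]$.

The data \eqref{5.xi} do not depend on $m$ or $T$, are smooth outside the origin, and tend to $\xi^0$ as $\tau_0\to0$. This proves the theorem.
\end{proof}

Theorems \ref{Th.uni} and \ref{Th.non} together give \eqref{0.main}. Combined with the result of \cite{KZ} for $\theta\ge\frac34$, they determine the critical exponent for all $\theta\in(\frac12,1]$.

\section{Appendix. The fractional Laplacian in expanding domains}\label{s6}

\begin{proof}[Proof of Lemma \ref{Lem.op}]
Extension by zero preserves both $\|\varphi\|$ and $\|\Nx\varphi\|=\|A^{1/2}\varphi\|$. By the Heinz interpolation inequality, $\|\Lambda^\theta\varphi\|\le\|B^{1/2}\varphi\|$. Estimates \eqref{1.sob} follow from the Sobolev inequality in $\R^3$ and duality.

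Let $p_s(x-x')$ be the Gaussian kernel and $p^\tau_s(x,x')$ the Dirichlet heat kernel of $\Omega_\tau$. Their difference solves the heat equation with zero initial data. Its boundary values lie between $0$ and $C\dist(x',\partial\Omega_\tau)^{-3}$. By the maximum principle,
\begin{equation}\label{6.p}
0\le p_s(x-x')-p_s^\tau(x,x')\le C\dist(x',\partial\Omega_\tau)^{-3}.
\end{equation}
By Bochner subordination, $P_t$ and $P_t^\tau$ are the averages of $p_s$ and $p_s^\tau$ with respect to the same probability measure in $s$. This proves \eqref{1.conv} and the first two inequalities in \eqref{1.ker}. The last inequality in \eqref{1.ker} is the classical bound for the stable kernel \cite{BG}.

Finally, let $\varphi\in C_0^\infty(\R^3)$, and let $\tau$ be so small that $\Omega_\tau$ contains its support. Then, in $\Omega_\tau$,
$$
B\varphi-\Lambda^{2\theta}\varphi=c_\theta\int_0^\infty(e^{s\Dx}\varphi-e^{-sA}\varphi)\frac{ds}{s^{1+\theta}}.
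$$
For each $s$, the difference in brackets tends to zero pointwise by \eqref{6.p} and is dominated by $e^{s\Dx}|\varphi|$. So it tends to zero in $L^r$. Its $L^r$-norm is at most $2\min(s\|\Dx\varphi\|_r,\|\varphi\|_r)$, and dominated convergence in $s$ completes the proof.
\end{proof}

\end{document}
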